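\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\qp}{\operatorname{qp}}
\newcommand{\snorm}[1]{\lVert#1\rVert}

\title{Effective bounds for all three-point polynomial configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1,P_2\in\Z^D[y]$ be arbitrary polynomial maps vanishing at zero. We prove that a subset of $\{1,\ldots,N\}^D$ containing no configuration $x,\,x+P_1(y),\,x+P_2(y)$ with $y\ge1$ has size $\ll N^D\exp(-(\log\log\log N)^c)$, where $c>0$ depends only on the degrees. This solves the three-point case, in every dimension, of Gowers's problem on reasonable bounds in the Bergelson--Leibman theorem.
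\end{abstract}

\maketitle

\section{Introduction}

Bergelson and Leibman \cite{BL} proved that if $P_1,\ldots,P_k\in\Z^D[y]$ vanish at zero, then every subset of $\Z^D$ of positive upper density contains a configuration
\begin{equation}\label{eq:config}
x,\ x+P_1(y),\ \ldots,\ x+P_k(y)\qquad(y\ge1).
\end{equation}
Their proof gives no bounds, and Gowers \cite[Problem~11.4]{Gow2} asked for reasonable ones. Here ``reasonable'' is usually understood to mean a density bound involving a fixed number of iterated logarithms.

For two points the circle method applies, as in the work of S\'ark\"ozy \cite{Sar}. Beyond two points, the known results concern particular families. In dimension one, Prendiville \cite{Pre} treated arithmetic progressions with perfect power difference, and Peluse \cite{Pel}, following her work with Prendiville \cite{PP}, treated polynomials of distinct degrees. Peluse, Sah, and Sawhney \cite{PSS} obtained an iterated logarithm bound for three-term progressions with difference $y^2-1$ by comparing their count with that of ordinary progressions. Altman and Sawhney \cite{AS} extended this comparison to progressions of any length with difference $P(y)$, where $P(0)=0$. The pattern $x,x+y,x+2y,x+y^3$ was recently handled in \cite{BGS}.

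In higher dimensions three points already present difficulties. The basic linear example is the corner $(a,b),(a+y,b),(a,b+y)$. Shkredov \cite{Shk} gave the first reasonable bound for corners, and Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS} gave a quasipolynomial one. Peluse, Prendiville, and Shao \cite{PPS} treated $(a,b),(a+y,b),(a,b+y^2)$; see \cite{GMZ} for other distinct monomials. Kravitz, Kuca, and Leng \cite{KKLa} treated corners whose side is a polynomial with a simple integer root, and perfect power sides are the subject of \cite{Pow}. These results do not cover, for example, corners of side $y^2+y^3$ or the pattern $(a,b),(a+y^2,b),(a,b+y^2+y)$. They also leave aside general vector polynomials, whose coefficients point in several directions. For these, He and Shao \cite{HS} recently obtained results over finite fields under an independence hypothesis.

We prove a reasonable bound for every three-point case of \eqref{eq:config}. There is no hypothesis on the dimension, the degrees, the directions, or the linear relations among the polynomials.

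\begin{theorem}\label{thm:main}
For every $d\ge1$ there is $c=c(d)>0$ such that the following holds. Let $D\ge1$, and let $P_1,P_2\in\Z^D[y]$ have degree at most $d$ and satisfy $P_1(0)=P_2(0)=0$. If $S\subseteq\{1,\ldots,N\}^D$ contains no configuration
\[x,\ x+P_1(y),\ x+P_2(y)\qquad(y\ge1),\]
then
\[|S|\ll_{P_1,P_2}N^D\exp\big(-(\log\log\log N)^c\big).\]
\end{theorem}

All of these configurations are linear images of a single one, the corner whose side lies on the moment curve. Write
\[\gamma(y)=(y,y^2,\ldots,y^d),\qquad I_M=\prod_{j=1}^d\{0,1,\ldots,M^j-1\}.\]

\begin{theorem}\label{thm:moment}
For every $d\ge1$ there is $C=C(d)$ such that the following holds. If $0<\delta\le1/10$ and $M\ge\exp\exp\exp(\log^C(1/\delta))$, then every $A\subseteq I_M\times I_M$ of density at least $\delta$ contains a configuration
\[(a,b),\ (a+\gamma(y),b),\ (a,b+\gamma(y))\qquad(y\ge1).\]
\end{theorem}

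\begin{remark*}
By shifting $y$, Theorem~\ref{thm:main} applies whenever $P_1$ and $P_2$ have a common integer root. It therefore contains the iterated logarithm bounds of \cite{PSS,KKLa}. If $0,P_1,P_2$ are distinct, replacing $y$ by a large multiple of $y$ makes the three points distinct. Several special cases above have better bounds than ours. We do not treat intersective polynomials without an integer root. Nor do we treat four points, where the problem includes three-dimensional corners.
\end{remark*}

The main definitions are in Section~\ref{sec:notation}. Section~\ref{sec:sketch} describes the argument and the earlier ideas on which it draws.

\section{Notation and key definitions}\label{sec:notation}

Write $[X]=\{1,\ldots,\lfloor X\rfloor\}$ and $[\pm X]=\Z\cap[-X,X]$. Apart from characters and nilsequences, all functions are real-valued. The degree $d$ is fixed. Implied constants may depend on $d$, and on the lattices and polynomials in the statement being proved. We always take $0<\eps\le1/10$, and $\qp(\eps)$ denotes a quantity $\exp(\log^{O(1)}(1/\eps))$ which may change between occurrences. In hypotheses such as $M\ge\eps^{-O(1)}$, the constant is understood to be sufficiently large.

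\subsection{Box norms}
Let $f$ be a function on a finite abelian group. For $k=(k_1,\ldots,k_r)$ and $h=(h_i^0,h_i^1)_{i\le r}$, put
\[\Delta_kf(x)=\prod_{\omega\in\{0,1\}^r}f(x+\omega\cdot k),\qquad
\Delta'_hf(x)=\prod_{\omega\in\{0,1\}^r}f(x+h_1^{\omega_1}+\cdots+h_r^{\omega_r}).\]
For a nonempty list $\mc B=(\mu_1,\ldots,\mu_r)$ of probability measures, define
\[\snorm f_{\mc B}^{2^r}=\E_x\E_{h_i^0,h_i^1\sim\mu_i}\Delta'_hf(x).\]
In such a list a subgroup stands for its uniform measure, and $L^s$ stands for $s$ copies of $L$. Write $\wt\mu(x)=\mu(-x)$. We use the following standard facts.
\begin{enumerate}
\item[(B1)] The norm does not depend on the order of the list. It does not decrease when an entry is added, or when a subgroup is replaced by a smaller one.
\item[(B2)] We have $\snorm f_{\mc B,\mu}^{2^{r+1}}=\E_h\snorm{\Delta'_hf}_\mu^2=\E_{k\sim\mu*\wt\mu}\snorm{\Delta_kf}_{\mc B}^{2^r}$. Hence $\mu*\wt\mu\le K\nu*\wt\nu$ implies $\snorm f_{\mc B,\mu}^{2^{r+1}}\le K\snorm f_{\mc B,\nu}^{2^{r+1}}$.
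\item[(B3)] If $k_1,\ldots,k_r$ are independent and each $b_i$ is $1$-bounded and does not depend on $k_i$, then
\[\Big|\E_kF(k)\prod_{i=1}^rb_i(k)\Big|^{2^r}\le\E_{k^0,k^1}\prod_{\omega\in\{0,1\}^r}F(k_1^{\omega_1},\ldots,k_r^{\omega_r}).\]
\item[(B4)] For subgroups $B_1,\ldots,B_r$, we have $|\E_x\E_{k_i\in B_i}\prod_\omega f_\omega(x+\omega\cdot k)|\le\prod_\omega\snorm{f_\omega}_{B_1,\ldots,B_r}$.
\end{enumerate}

\subsection{Graded lattices and the counting operator}
\begin{definition}
A \emph{graded lattice} is a direct sum $V=V_1\oplus\cdots\oplus V_d$ of free abelian groups of finite rank. A \emph{graded sublattice} is a subgroup $L=\bigoplus_j(L\cap V_j)$ such that $V/L$ is torsion-free. For a positive integer $M$, put
\[V(M)=\bigoplus_{j=1}^dV_j/M^jV_j.\]
\end{definition}
Then $L(M)$ is a subgroup of $V(M)$ with quotient $(V/L)(M)$. In box norms we write $L$ for $L(M)$.

Polynomial variables will have weight $1$ or $1/2$. Unless another range is specified, a variable of weight $w$ ranges over $[\pm M^w]$. A polynomial with coefficients in $V$ is \emph{homogeneous} if, for each $j$, its $V_j$-component involves only monomials of weight $j$. Its \emph{hull} is the smallest graded sublattice containing its coefficients.

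The main example is $V=\Z^d\times\Z^d$, where the $j$th coordinate of each factor lies in $V_j$. Give $y$ weight $1$ and put
\[R_0(y)=0,\qquad R_1(y)=(\gamma(y),0),\qquad R_2(y)=(0,\gamma(y)).\]
The hull of $R_i-R_j$ is denoted by $H_{ij}=H_{ji}$. Thus
\[H_{01}=\Z^d\times0,\qquad H_{02}=0\times\Z^d,\qquad H_{12}=\{(t,-t):t\in\Z^d\},\]
and $V$ is the direct sum of any two of these. We identify $V(M)$ with $I_M^2=I_M\times I_M$.

\begin{definition}
Given $M_*\le M$ and functions $f_0,f_1,f_2$ on $V(M)$, define the counting operator and its dual functions by
\[\Lambda(f_0,f_1,f_2)=\E_x\E_{y\in[M_*]}\prod_{i=0}^2f_i(x+R_i(y)),\qquad
\mc D_i(x)=\E_{y\in[M_*]}\prod_{j\ne i}f_j(x+R_j(y)-R_i(y)).\]
A \emph{cut function} of type $0$, $1$, or $2$ is, respectively, a function of $(a,b)\in I_M^2$ of the form
\[X(a)Y(b),\qquad Y(b)Z(a+b),\qquad X(a)Z(a+b),\]
where $X,Y,Z\colon\Z^d\to[-1,1]$.
\end{definition}
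If $\{i,j,l\}=\{0,1,2\}$, the product of a $1$-bounded $H_{ij}$-invariant function and a $1$-bounded $H_{il}$-invariant function is a cut function of type $i$.

For nilmanifolds, Mal'cev bases, complexity, and polynomial sequences we follow \cite{GT} and \cite[Appendix~A]{PSS}.

\section{Proof sketch}\label{sec:sketch}

Like \cite{PSS,KKLa,AS}, we compare a polynomial count with a linear one. For the moment curve, however, the two counts can differ for reasons unrelated to congruences. Suppose that $d\ge2$, and put $z=a+b+\gamma(y)$. Then
\[(z_1-a_1-b_1)^2=z_2-a_2-b_2.\]
This writes $2a_1b_1$ as a function of $(b,z)$ plus a function of $(a,z)$, and these two pairs are determined by the second and third points of the configuration. So the phase $\exp(4\pi i\alpha a_1b_1)$ can contribute to $\Lambda$ for every real $\alpha$, although for generic $\alpha$ it is negligible in the count of ordinary corners. We therefore make the comparison locally, on small copies of $I_M^2$ chosen according to the set.

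The main step is an inverse theorem, Theorem~\ref{thm:inverse}. It says that if $\Lambda(f_0,f_1,f_2)$ is large, then $f_i$ correlates on a box with a cut function of type $i$ times a nilsequence. PET induction \cite{Ber} and concatenation \cite{TZ,KKLb} give control by some box norm. Its directions need not fill out the lattices $H_{ij}$, and they occur many times. We improve the list of directions by two moves.

The first move enlarges a direction $L$ in a norm of $\mc D_i$, unless $L$ already contains some $H_{ij}$. It rests on a PET argument that first removes the other two functions and then continues in $V/L$. We never need to compute the directions produced by PET, since it is enough that they are nonzero in the quotient. The second move exchanges one copy of $H_{ij}$ in a norm of $\mc D_i$ for one copy of $H_{jl}$ in a norm of $f_l$. From the point $l$, the remaining copies of $H_{ij}$ lie along the opposite side of the triangle, so the first move enlarges them to all of $V$. One circuit of the triangle gives control by
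\[\snorm{f_0}_{H_{01},H_{02},V^s},\]
with each proper direction occurring once, and with polynomial bounds.

Both moves use the dual--difference interchange of Peluse and Prendiville \cite{PP}. Passing norms between functions is the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}, developed over finite fields in \cite{Kuc,HS}. The first move is related to the relative concatenation of \cite{DKKST}. An inverse theorem for mixed norms of the above kind is due to Leng \cite{Len}. We derive the case we need from the inverse theorem of Leng, Sah, and Sawhney \cite{LSSa}.

The dilations $(t_j)\mapsto(q^jt_j)$ preserve the moment curve. As in \cite{Pre}, this lets us pass to dilated boxes, which we call grids, and as in \cite{LSSb} we can make a nilsequence nearly constant on them. On grids, then, only cut functions matter. We approximate $1_A$ by sums of cut functions in the manner of Frieze and Kannan \cite{FrK}. We also make the factors $Z$ Fourier uniform, an idea used for corners in \cite{Shk,Man}. The count for the approximants is then almost independent of the side of the corner, so the polynomial and linear counts agree. The linear count is large by \cite{JLLOS}.

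\subsection{Organization of the paper}
Section~\ref{sec:PET} contains the PET argument, and Section~\ref{sec:smooth} proves the inverse theorem. Section~\ref{sec:grid} localizes it to grids. Section~\ref{sec:main} compares the two counts and proves Theorems~\ref{thm:main} and~\ref{thm:moment}.

\section{Control for invariant functions}\label{sec:PET}

In this section and the next we assume that $M\ge\eps^{-O(1)}$ and $\eps M\le M_*\le M$. Here $V$ is any graded lattice. The goal is the following statement.

\begin{proposition}\label{prop:PET}
Let $L$ be a graded sublattice of $V$. Let $T_1,\ldots,T_k$, with $k\ge1$, be homogeneous polynomials in a variable $y$ of weight $1$, each nonzero modulo $L$. There are graded sublattices $L_1,\ldots,L_s\supsetneq L$, with $s\ge2$, having the following property. If $u,f_1,\ldots,f_k$ are $1$-bounded functions on $V(M)$, $u$ is $L$-invariant, and
\[\Big|\E_x\E_{y\in[M_*]}u(x)\prod_{i=1}^kf_i(x+T_i(y))\Big|\ge\eps,\]
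then $\snorm u_{L_1,\ldots,L_s}\ge\eps^{O(1)}$.
\end{proposition}

\subsection{Equidistribution and concatenation}
Let $\mu_K$ be the uniform measure on $K(M)$. If $\mu$ is a probability measure on $K(M)$, Fourier inversion gives
\begin{equation}\label{eq:flat}
\mu*\wt\mu\le\Big(\sum_\xi|\wh\mu(\xi)|^2\Big)\mu_K,
\end{equation}
where $\xi$ runs over the characters of $K(M)$.

\begin{lemma}\label{lem:weyl}
Let $R$ be a homogeneous polynomial with hull $K$, and let $\nu$ be its distribution in $K(M)$. Then $\sum_\xi|\wh\nu(\xi)|^p=O(1)$ for every sufficiently large constant $p$.
\end{lemma}
\begin{proof}
A character is given by homomorphisms $\xi_j\colon K\cap V_j\to M^{-j}\Z/\Z$. Suppose that $|\wh\nu(\xi)|\ge\beta$, where $0<\beta\le1/2$. We apply Weyl's inequality in several variables, which is the abelian case of \cite[Theorem~8.6]{GT} as corrected in the erratum. Either $M\le\beta^{-O(1)}$, or there is $1\le q\le\beta^{-O(1)}$ such that
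\[\snorm{q\xi_j(v)}_{\mathbf R/\Z}\le\beta^{-O(1)}M^{-j}\]
for every $j$ and every coefficient $v\in V_j$ of $R$. In either case there are $\beta^{-O(1)}$ possibilities for the values $\xi_j(v)$. The coefficients generate a subgroup of finite index in $K$, so there are $\beta^{-O(1)}$ such characters. Now sum dyadically in $\beta$.
\end{proof}

We use the concatenation theorem of Kravitz, Kuca, and Leng in the following form.

\begin{theorem}[{\cite[Corollary~6.4]{KKLb}}]\label{thm:concat}
Let $r\ge1$ and let $p$ be a power of two. There is $t=t(r,p)\ge p$ such that the following holds. Let $u$ be a $1$-bounded function on a finite abelian group. For $i\in[r]$ and $\theta$ in a finite set, let $\mu_{i,\theta}$ be the uniform measure on a finite multiset. If $\E_\theta\snorm u_{\mu_{1,\theta},\ldots,\mu_{r,\theta}}\ge\eps$, then
\[\E_{\theta_1,\ldots,\theta_t}\snorm u_{\mc B(\theta_1,\ldots,\theta_t)}\ge\eps^{O_{r,p}(1)},\]
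where $\mc B(\theta_1,\ldots,\theta_t)$ lists the measures $\mu_{i,\theta_{k_1}}*\cdots*\mu_{i,\theta_{k_p}}$ with $i\in[r]$ and $1\le k_1<\cdots<k_p\le t$.
\end{theorem}

\begin{lemma}\label{lem:concat}
Let $n$ have weight $1/2$, let $r\ge2$, and let $nc_1(\mathbf m),\ldots,nc_r(\mathbf m)$ be homogeneous polynomials with hulls $K_1,\ldots,K_r$. Let $\mu_{i,\mathbf m}$ be the distribution of $nc_i(\mathbf m)$ for fixed $\mathbf m$. There is $s=O(1)$ such that, for $1$-bounded $u$,
\[\E_{\mathbf m}\snorm u_{\mu_{1,\mathbf m},\ldots,\mu_{r,\mathbf m}}\ge\eps\quad\Longrightarrow\quad\snorm u_{K_1^s,\ldots,K_r^s}\ge\eps^{O(1)}.\]
\end{lemma}
\begin{proof}
Let $\nu_i$ be the distribution of $(n-n')c_i(\mathbf m)$, so that $\wh{\nu_i}(\xi)=\E_{\mathbf m}|\wh{\mu_{i,\mathbf m}}(\xi)|^2$. By Lemma~\ref{lem:weyl}, for a large power of two $p$ we have
\[\E_{\mathbf m_1,\ldots,\mathbf m_p}\sum_{\xi\in\wh{K_i(M)}}\ \prod_{k=1}^p|\wh{\mu_{i,\mathbf m_k}}(\xi)|^2=\sum_\xi\wh{\nu_i}(\xi)^p=O(1).\]
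Apply Theorem~\ref{thm:concat}. By Markov's inequality there is a choice of parameters for which the resulting norm is at least $\eps^{O(1)}$ and every measure $\mu$ in its list has $\sum_\xi|\wh\mu(\xi)|^2\le\eps^{-O(1)}$ on the corresponding $K_i(M)$. By \eqref{eq:flat} and (B2), these measures can be replaced one at a time by the $K_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:PET}}
\begin{proof}
\noindent\textbf{Step 1: Systems and differencing.}
Put $N_0=\lfloor\eps M^{1/2}/4\rfloor$. We use variables $n$ and $\mathbf m=(m_0,m_1,\ldots)$, where $m_0$ has weight $1$ and all the others have weight $1/2$. Degrees and leading coefficients always refer to $n$. A \emph{system} is a finite family $\mc R$ of homogeneous polynomials, with a function $g_R\in\{u,f_1,\ldots,f_k\}$ attached to each member, such that
\begin{equation}\label{eq:system}
\E_{\mathbf m}\Big|\E_{n\in[N_0]}\E_x\prod_{R\in\mc R}g_R(x+R(n,\mathbf m))\Big|\ge\eps^{O(1)}.
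\end{equation}
Since $N_0^2\le\eps M_*/16$, we may replace $y$ by $m_0+n^2$ in the hypothesis and then enlarge the range of $m_0$. Our first system thus consists of $0$, carrying $u$, and the polynomials $T_i(m_0+n^2)$, carrying $f_i$. We call the member $0$ \emph{distinguished}.

To \emph{difference} a system at a member $S$, delete every $R$ for which $R-S$ does not depend on $n$. Then add, for every remaining $R$, its \emph{twin}
\[R'(n)=R(n+m)-S(n+m)+S(n),\]
where $m$ is a new variable and $g_{R'}=g_R$. The result is again a system. Indeed, replace $x$ by $x-S(n)$ and let $G_n(x)$ be the product of the factors that are not deleted. By Cauchy--Schwarz, the inner average in \eqref{eq:system} is at most $\snorm{\E_nG_n}_2$. Van der Corput's inequality gives
\[\snorm{\E_nG_n}_2^2\le\frac1H\sum_{|m|<H}|\E_n\E_xG_n(x)G_{n+m}(x)|+O(H/N_0).\]
Take $H=\lfloor\eps^CM^{1/2}\rfloor$ with $C$ large, enlarge the range of $m$, and undo the change of variable.

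\smallskip
\noindent\textbf{Step 2: Eliminating a chosen subfamily.}
Declare some members \emph{active}, and let a twin be active exactly when its original is. We claim that finitely many differencings, each at an active member, remove all active members.

Fix an active $S$. For $e\ge1$, let $w_e$ be the number of distinct leading coefficients among the polynomials $R-S$ of degree $e$ with $R$ active. Differencing at $S$ leaves these numbers unchanged, since $R'-S$ is a shift of $R-S$. If active members remain, choose one of them, $S^*$, for which the degree $e$ of $S^*-S$ is least. Replacing $S$ by $S^*$ lowers $w_e$ by one and preserves $w_{e'}$ for $e'>e$. So $(w_{2d},\ldots,w_1)$ decreases lexicographically, which proves the claim. These operations depend only on the polynomials.

\smallskip
\noindent\textbf{Step 3: Reduction to a linear system on the quotient.}
Consider the following property.
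\begin{itemize}
\item[$(*)$] The distinguished member is present and is not active. Modulo $L$, every other member has degree at least $1$, and every active member has degree at least $2$.
\end{itemize}
Differencing at an active $S$ preserves $(*)$. The distinguished member is not deleted, and its twin $S(n)-S(n+m)$ has degree at least $1$ modulo $L$. Any other twin $R'$ specializes to $R$ at $m=0$, so its degree modulo $L$ is at least that of $R$.

First declare the members carrying $f_1,\ldots,f_k$ active. Property $(*)$ holds because we substituted $m_0+n^2$ for $y$. Eliminate these members. Every remaining factor is a copy of $u$, so we may pass to $V/L$, where we work from now on.

Let $e$ be the largest degree in the system. If $e\ge2$, declare the members of degree $e$ active, so that $(*)$ holds. Since $R'-R$ has degree less than $e$, the members that are not active continue to have degree less than $e$. Eliminating the active members therefore lowers the largest degree. Repeating this, we reach
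\[\E_{\mathbf m}\Big|\E_{n\in[N_0]}\E_xu(x)\prod_{i=1}^rg_i(x+nc_i(\mathbf m)+b_i(\mathbf m))\Big|\ge\eps^{O(1)},\]
with $g_i$ being $1$-bounded and every $c_i$ a nonzero polynomial with coefficients in $V/L$. We have $r\ge1$, since the last differencing created a twin of $0$. By repeating a polynomial with the function $1$ attached, we may assume that $r\ge2$.

\smallskip
\noindent\textbf{Step 4: The linear system.}
Replace $n$ by $n+n_1+\cdots+n_r$, where $n_i\in[\eps^CM^{1/2}]$ and $C$ is large. Then replace $x$ by $x-\sum_in_ic_i(\mathbf m)$. The factor $g_i$ no longer depends on $n_i$. Apply (B3), and use (B2) to enlarge the ranges of the $n_i$. This gives the hypothesis of Lemma~\ref{lem:concat} on $V/L$, with $\eps^{O(1)}$ in place of $\eps$. The hulls $K_i$ are nonzero, and their preimages in $V$, suitably repeated, are the required sublattices.
\end{proof}

\section{The inverse theorem}\label{sec:smooth}

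From now on $V=\Z^d\times\Z^d$. This section proves the following.

\begin{theorem}\label{thm:inverse}
Let $f_0,f_1,f_2$ be $1$-bounded functions on $V(M)$ with $|\Lambda(f_0,f_1,f_2)|\ge\eps$, and let $i\in\{0,1,2\}$. There are a cut function $\phi$ of type $i$, a box $J\subseteq I_M^2$, and a $1$-bounded nilsequence $\psi(x)=F(g(x)\Gamma)$ on $\Z^{2d}$ such that
\[|\E_{x\in I_M^2}f_i(x)\phi(x)1_J(x)\psi(x)|\ge1/\qp(\eps).\]
The nilmanifold has degree $O(1)$, dimension at most $\log^{O(1)}(1/\eps)$, and complexity at most $\qp(\eps)$, and $\snorm F_{\mathrm{Lip}}\le\qp(\eps)$.
\end{theorem}

\subsection{Dual--difference interchange}
The first part of the next lemma is the usual interchange. The second part converts information about the invariant functions that it produces into information about the dual function.

\begin{lemma}\label{lem:interchange}
Let $\mc B=(B_1,\ldots,B_r)$ be a nonempty list of subgroups of a finite abelian group, and let $L$ be another subgroup. Let $\mc D=\E_yF_y$ be an average of $1$-bounded functions. There are $1$-bounded $L$-invariant functions $U_h$, indexed by $h\in\prod_iB_i^2$, such that
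\begin{enumerate}
\item[(i)] $\E_h\E_{x,y}U_h(x)\Delta'_hF_y(x)\ge\snorm{\mc D}_{\mc B,L}^{2^{2r+1}}$;
\item[(ii)] $\E_h\snorm{U_h}_{\mc N}\le\snorm{\mc D}_{\mc B,\mc N}$ for every nonempty list $\mc N$ of subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k\in\prod_iB_i$, put $u_k(x)=\E_{\ell\in L}\Delta_k\mc D(x+\ell)$, and define
\[U_h=\prod_{\omega\in\{0,1\}^r}u_{(h_1^{\omega_1},\ldots,h_r^{\omega_r})}.\]
Expanding one copy of $\mc D$, we have
\[\snorm{\mc D}_{\mc B,L}^{2^{r+1}}=\E_{x,k}u_k(x)\Delta_k\mc D(x)=\E_{x,y}\E_ku_k(x)F_y(x+k_1+\cdots+k_r)\prod_{\omega\ne(1,\ldots,1)}\mc D(x+\omega\cdot k).\]
Each factor in the last product omits some $k_i$. Thus (B3) and Jensen's inequality give (i).

For (ii), let $\mc N=(N_1,\ldots,N_s)$. Given $g\in\prod_jN_j$ and elements $\ell_\tau\in L$ indexed by $\tau\in\{0,1\}^s$, put
\[\Psi_{g,\ell}(x)=\prod_\tau\mc D(x+\tau\cdot g+\ell_\tau).\]
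Write $k=(h_1^0,\ldots,h_r^0)$. In $\E_h\snorm{U_h}_{\mc N}^{2^s}=\E_{h,x,g}\Delta_gU_h(x)$, the term $\omega=0$ contributes the factor $\Delta_gu_k(x)=\E_\ell\Delta_k\Psi_{g,\ell}(x)$. After this expansion, every factor other than $\Psi_{g,\ell}(x+k_1+\cdots+k_r)$ omits some $k_i$. By (B3),
\[\big(\E_h\snorm{U_h}_{\mc N}^{2^s}\big)^{2^r}\le\E_\ell\E_g\snorm{\Psi_{g,\ell}}_{\mc B}^{2^r}.\]
For fixed $\ell$, the average over $g$ is an expression of the form (B4) for the list $(\mc B,\mc N)$, in translates of $\mc D$. It is therefore at most $\snorm{\mc D}_{\mc B,\mc N}^{2^{r+s}}$. Jensen's inequality gives (ii).
\end{proof}

\subsection{Two moves}
In the next two lemmas, $\{i,j,l\}=\{0,1,2\}$, the functions $f_0,f_1,f_2$ are $1$-bounded, and $\mc B$ is a nonempty list of graded sublattices.

\begin{lemma}\label{lem:enlarge}
Let $L$ be a graded sublattice. There is a nonempty list $\mc N$ of graded sublattices, each containing $L+H_{ij}$ or $L+H_{il}$, such that
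\[\snorm{\mc D_i}_{\mc B,L}\ge\eps\quad\Longrightarrow\quad\snorm{\mc D_i}_{\mc B,\mc N}\ge\eps^{O(1)}.\]
\end{lemma}
\begin{proof}
We use downward induction on the rank of $L$. If $L$ contains $H_{ij}$ or $H_{il}$, take $\mc N=(L)$. Otherwise $R_j-R_i$ and $R_l-R_i$ are nonzero modulo $L$. By Lemma~\ref{lem:interchange}(i),
\begin{equation}\label{eq:interchanged}
\E_h\E_x\E_{y\in[M_*]}U_h(x)\,\Delta'_hf_j(x+R_j(y)-R_i(y))\,\Delta'_hf_l(x+R_l(y)-R_i(y))\ge\eps^{O(1)}.
\end{equation}
The inner average is at least $\eps^{O(1)}$ for a proportion $\eps^{O(1)}$ of the $h$. Proposition~\ref{prop:PET} gives $\E_h\snorm{U_h}_{L_1,\ldots,L_s}\ge\eps^{O(1)}$, for fixed graded sublattices strictly containing $L$. By Lemma~\ref{lem:interchange}(ii), $\snorm{\mc D_i}_{\mc B,L_1,\ldots,L_s}\ge\eps^{O(1)}$. Each new entry has larger rank than $L$, so we may apply the induction hypothesis to each in turn.
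\end{proof}

\begin{lemma}\label{lem:pass}
If $\snorm{\mc D_i}_{\mc B,H_{ij}}\ge\eps$, then $\snorm{f_l}_{\mc B,H_{jl}}\ge\eps^{O(1)}$.
\end{lemma}
\begin{proof}
We again have \eqref{eq:interchanged}, and now $U_h$ is $H_{ij}$-invariant. Replacing $x$ by $x-R_j(y)+R_i(y)$ removes $y$ from the first two factors. Let $\nu$ be the distribution of $R_l(y)-R_j(y)$ for $y\in[M_*]$. Cauchy--Schwarz gives $\E_h\snorm{\Delta'_hf_l}_\nu^2\ge\eps^{O(1)}$, that is, $\snorm{f_l}_{\mc B,\nu}\ge\eps^{O(1)}$. By (B2) we may enlarge the range of $y$ in the definition of $\nu$ to $[\pm M]$.

For $1$-bounded $g$ we have $\sum_\xi|\wh g(\xi)|^2\le1$, and hence
\[\snorm g_\nu^{2p}=\Big(\sum_\xi|\wh g(\xi)|^2|\wh\nu(\xi)|^2\Big)^p\le\sum_\xi|\wh g(\xi)|^2|\wh\nu(\xi)|^{2p}=\snorm g_{\nu^{*p}}^2.\]
So $\snorm{f_l}_{\mc B,\nu^{*p}}\ge\eps^{O(1)}$ for any constant $p$. Lemma~\ref{lem:weyl}, \eqref{eq:flat}, and (B2) allow us to replace $\nu^{*p}$ by $H_{jl}$.
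\end{proof}

\begin{proposition}\label{prop:control}
There is $2\le s=O(1)$ such that, for $1$-bounded functions and $\{i,j,l\}=\{0,1,2\}$,
\[|\Lambda(f_0,f_1,f_2)|\ge\eps\quad\Longrightarrow\quad\snorm{f_i}_{H_{ij},H_{il},V^s}\ge\eps^{O(1)}.\]
\end{proposition}
\begin{proof}
Say that a list $\mc N$ \emph{controls} $f_i$ if $|\Lambda(f_0,f_1,f_2)|\ge\eps$ implies $\snorm{f_i}_{\mc N}\ge\eps^{O(1)}$, for all $\eps$ and all $1$-bounded functions under our standing assumptions. Define control of $\mc D_i$ in the same way. Any list that controls $f_i$ also controls $\mc D_i$. Indeed, replacing $f_i$ by $\mc D_i$ in $\Lambda$ gives $\snorm{\mc D_i}_2^2\ge\eps^2$.

The argument is symmetric in the indices, so take $i=0$. By Proposition~\ref{prop:PET} with $L=0$, some list of length at least two controls $f_0$, and hence $\mc D_0$. Apply Lemma~\ref{lem:enlarge} to each entry, and then (B1). For some constant $r\ge2$,
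\[(H_{01}^r,H_{02}^r)\quad\text{controls }\mc D_0.\]
Lemma~\ref{lem:pass}, applied to a copy of $H_{01}$, shows that $(H_{01}^{r-1},H_{02}^r,H_{12})$ controls $f_2$, and hence $\mc D_2$. Apply Lemma~\ref{lem:enlarge} to each remaining copy of $H_{01}$. Since $H_{01}+H_{02}=H_{01}+H_{12}=V$, for some constant $r'$,
\[(V^{r'},H_{02}^r,H_{12})\quad\text{controls }\mc D_2.\]
Lemma~\ref{lem:pass}, applied to a copy of $H_{02}$, shows that $(V^{r'},H_{02}^{r-1},H_{12},H_{01})$ controls $f_1$, and hence $\mc D_1$. Enlarging the remaining copies of $H_{02}$ in the same way, we find a constant $s\ge2$ such that
\[(V^s,H_{12},H_{01})\quad\text{controls }\mc D_1.\]
Finally, Lemma~\ref{lem:pass} applied to $H_{12}$ shows that $(V^s,H_{01},H_{02})$ controls $f_0$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:inverse}}
We need the inverse theorem for the Gowers norms.

\begin{theorem}[{\cite[Theorem~1.2]{LSSa}}]\label{thm:LSS}
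Let $k\ge2$ be fixed. If $f$ is $1$-bounded and $\snorm f_{U^k[N]}\ge\eps$, then $|\E_{n\in[N]}f(n)F(g(n)\Gamma)|\ge1/\qp(\eps)$ for a $1$-bounded nilsequence of degree $k-1$. Its dimension is at most $\log^{O(1)}(1/\eps)$, and its complexity and Lipschitz norm are at most $\qp(\eps)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Write $f=f_i$. Decompose $v,v'\in V(M)$ as $v=\alpha+\beta$ and $v'=\alpha'+\beta'$, with $\alpha,\alpha'\in H_{ij}(M)$ and $\beta,\beta'\in H_{il}(M)$. On $W=V(M)\times V(M)$, define
\[\Phi(v,v')=f(\alpha+\beta)f(\alpha'+\beta)f(\alpha+\beta')f(\alpha'+\beta').\]
Let $E=\{(v,v)\}$ be the diagonal subgroup. By Proposition~\ref{prop:control},
\[\snorm\Phi_{E^s}^{2^s}=\snorm f_{H_{ij},H_{il},V^s}^{2^{s+2}}\ge\eps^{O(1)}.\]
Each of the four factors of $\Phi$ is invariant under translation of the two variables that it omits. Call these subgroups $K_1,\ldots,K_4$. Each satisfies $K_n+E=W$.

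Suppose that $\snorm\Phi_{\mc B,E}\ge\eps^{O(1)}$ with $\mc B$ nonempty, and apply Lemma~\ref{lem:interchange} to the single function $\Phi$. Since $\Delta'_h\Phi$ is also a product of four functions invariant under $K_1,\ldots,K_4$, (B3) gives
\[|\E\,U_h\Delta'_h\Phi|\le\snorm{U_h}_{K_1,K_2,K_3,K_4}=\snorm{U_h}_{W,W,W,W}.\]
The equality holds because $U_h$ is $E$-invariant. The two parts of the lemma now give $\snorm\Phi_{\mc B,W,W,W,W}\ge\eps^{O(1)}$. Doing this for each of the $s$ copies of $E$, we obtain
\[\snorm\Phi_{U^{4s}(W)}\ge\eps^{O(1)}.\]

Write $W=\prod_{k=1}^{4d}\Z/n_k\Z$ and identify it with $I_M^4$. Cut this into $O(1)$ boxes whose $k$th side has at most $n_k/2$ elements. By the triangle inequality, $\snorm{\Phi1_\Omega}_{U^{4s}(W)}\ge\eps^{O(1)}$ for one such box $\Omega$. Four points of $\Omega$ form an additive quadruple in $W$ if and only if their images under
\[\lambda(x)=1+\sum_kx_kn_1\cdots n_{k-1}\]
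form one in $\Z$. Thus $\lambda$ matches the parallelepipeds in $\Omega$ with those in $\lambda(\Omega)$, and it carries $\Phi1_\Omega$ to a function on $[|W|]$ with $U^{4s}$-norm at least $\eps^{O(1)}$.

Apply Theorem~\ref{thm:LSS}, compose the resulting nilsequence with $\lambda$, and fix $v'$ by the pigeonhole principle. The cutoff becomes $1_J(v)$ for a box $J$. The last three factors of $\Phi$ form a cut function of type $i$ in $v$. This proves the theorem.
\end{proof}

\section{Passing to grids}\label{sec:grid}

For a positive integer $q$, let $q\star x$ be the result of multiplying each coordinate of $x$ in degree $j$ by $q^j$. Then $q\star\gamma(y)=\gamma(qy)$.

\begin{definition}
A \emph{grid} of scale $M$ is the image of $I_M^2$ under a map $x\mapsto x_0+q\star x$. We identify it with $I_M^2$ through this map. A \emph{$\kappa$-refinement} of a grid $Q$ of scale $M$ is a random grid $Q'\subseteq Q$, always of scale at least $M^\kappa$, such that a uniform point of $Q'$ has distribution within $M^{-\kappa}$, in total variation, of the uniform distribution on $Q$.
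\end{definition}

The restriction of a cut function to a grid is a cut function of the same type. If a set has no configuration as in Theorem~\ref{thm:moment}, then neither does its restriction to a grid. A $\kappa$-refinement followed by $\kappa'$-refinements is a $(\kappa\kappa'/2)$-refinement, provided that $M^{\kappa\kappa'}\ge4$.

All our refinements are built from \emph{random translates}. Given $q$ and $M'$ with $qM'\le M^{1/2}$, choose uniformly among the translates of $q\star I_{M'}^2$ contained in $I_M^2$. The total variation error is $O(M^{-1/2})$.

We also use a standard recurrence estimate. For fixed $r$ and $w$, there is $c>0$ such that, for all real $\alpha_1,\ldots,\alpha_r$, all $w_1,\ldots,w_r\in[w]$, and all $X\ge1$,
\begin{equation}\label{eq:recur}
\min_{q\in[X]}\max_{i\le r}\snorm{\alpha_iq^{w_i}}_{\mathbf R/\Z}\ll X^{-c}.
\end{equation}
The case $r=1$ is a classical consequence of Weyl's inequality; see \cite[Section~5]{Gow1}. In general, choose $q_1\le X^{1/2}$ for $\alpha_1$, and take $q=q_1q'$, where $q'$ is chosen inductively below a sufficiently small power of $X$.

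\begin{lemma}\label{lem:poly}
For fixed $s$ there is $c>0$ such that the following holds for large $M$. Let $p$ be a real polynomial on $\Z^{2d}$ of degree at most $s$. There is a $c$-refinement of $I_M^2$ such that, on each of its grids and in the coordinates of that grid,
\[p=\theta+\sigma+z.\]
Here $\theta\in[0,1)$ is constant, $|\sigma|\le M^{-c}$, and $z$ is a polynomial with integer coefficients and degree at most $\deg p$.
\end{lemma}
\begin{proof}
We induct on $s$, the case $s=0$ being trivial. The substitution $x\mapsto x_0+q\star x$ multiplies each coefficient of total degree $s$ by a power $q^w$ with $1\le w\le ds$, whatever $x_0$ is. By \eqref{eq:recur}, some $q\le M^{1/4}$ brings all these coefficients within $M^{-c_1}$ of integers. Take a random translate with this $q$ and with $M'=\lfloor M^{c_2}\rfloor$, where $c_2$ is sufficiently small. On each grid, the part of degree $s$ is an integer polynomial plus $O(M^{-c_1/2})$. Apply the induction hypothesis on each grid to the part of lower degree.
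\end{proof}

\begin{lemma}\label{lem:nil}
Let $\psi$ be as in Theorem~\ref{thm:inverse}, and let $M\ge\exp(\qp(\eps))$. For some $\kappa=1/\qp(\eps)$, there is a $\kappa$-refinement of $I_M^2$ on each grid of which $\psi$ varies by at most $M^{-\kappa}$.
\end{lemma}
\begin{proof}
Let $X_1,\ldots,X_m$ be the Mal'cev basis of $G/\Gamma$, and let $N_j=\exp(\operatorname{span}(X_{j+1},\ldots,X_m))$. These are normal subgroups. We claim that after $j$ applications of Lemma~\ref{lem:poly}, on each grid we have
\[g(x)\Gamma=\exp((\theta_1+\sigma_1(x))X_1)\cdots\exp((\theta_j+\sigma_j(x))X_j)\,g_j(x)\Gamma,\]
where the $\theta_i$ and $\sigma_i$ come from that lemma and $g_j$ is a polynomial sequence with values in $N_j$.

Suppose that this holds for $j<m$. Let $p$ be the $(j+1)$st Mal'cev coordinate of $g_j$, and write $X=X_{j+1}$. By \cite[Lemma~6.7]{GT}, $p$ is a polynomial, and $\exp(p'X)$ is a polynomial sequence for every polynomial $p'$ of degree at most $\deg p$. Polynomial sequences form a group, so $g_j=\exp(pX)\wt g$ for a polynomial sequence $\wt g$ with values in $N_{j+1}$. Apply Lemma~\ref{lem:poly} to $p$. On each new grid,
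\[g_j=\exp((\theta+\sigma)X)\cdot\big(\exp(zX)\,\wt g\,\exp(-zX)\big)\cdot\exp(zX).\]
The last factor lies in $\Gamma$, and we take the middle factor to be $g_{j+1}$. This proves the claim.

After $m$ steps we have a $\kappa_0$-refinement with $\kappa_0=\exp(-O(m))$. On each grid, the points $g(x)\Gamma$ have representatives whose Mal'cev coordinates are within $M^{-\kappa_0}$ of a fixed point of $[0,1]^m$. By \cite[Lemma~A.4]{GT}, with the dependence on dimension recorded in \cite{TT}, $\psi$ varies by at most
\[\exp\big(\exp(m^{O(1)})\log\qp(\eps)\big)M^{-\kappa_0}.\]
Since $m\le\log^{O(1)}(1/\eps)$, this is at most $M^{-\kappa_0/2}$ under our hypothesis on $M$.
\end{proof}

\begin{proposition}\label{prop:local}
Under the hypotheses of Theorem~\ref{thm:inverse}, suppose also that $M\ge\exp(\qp(\eps))$. There are a cut function $\phi$ of type $i$ and a $(1/\qp(\eps))$-refinement $Q'$ of $I_M^2$ such that
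\[\E_{Q'}|\E_{x\in Q'}f_i(x)\phi(x)|\ge1/\qp(\eps).\]
\end{proposition}
\begin{proof}
Take $\phi$, $J$, and $\psi$ from Theorem~\ref{thm:inverse}. First pass to a random translate with $q=1$ and $M'=\lfloor M^{1/2}\rfloor$. The function $1_J$ is constant on it, except with probability $O(M^{-1/2})$. Then apply Lemma~\ref{lem:nil} on each grid. Up to an error $M^{-1/\qp(\eps)}$ in the correlation, $1_J\psi$ may be replaced by a constant of modulus at most one on each resulting grid.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The two counts on a grid}
Fix $0<\delta\le1/10$ and put $\eta=\delta/(100d)$. Let $Q$ be a grid of scale $M$, identified with $I_M^2$. Let $I^\circ$ consist of the $a\in I_M$ with $\eta M^j\le a_j<(1-\eta)M^j$ for all $j$. For $t\in\mc T=\prod_j[\pm\eta M^j]$, define
\[\Lambda_t(f_0,f_1,f_2)=\E_{a,b\in I_M}1_{I^\circ}(a)1_{I^\circ}(b)f_0(a,b)f_1(a+t,b)f_2(a,b+t).\]
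Because of the cutoffs, it makes no difference whether addition takes place in $V$ or in $V(M)$. Put
\[\Lambda^\gamma=\E_{y\in[\eta M]}\Lambda_{\gamma(y)},\qquad\Lambda^{\mathrm{Model}}=\E_{t\in\mc T}\Lambda_t,\qquad\wt\Lambda=\Lambda^\gamma-\Lambda^{\mathrm{Model}}.\]
We add a subscript $Q$ when the grid varies.

\begin{lemma}\label{lem:model}
If $\E_{x\in I_M^2}1_{A\cap(I^\circ\times I^\circ)}(x)\ge\delta/2$, then $\Lambda^{\mathrm{Model}}(1_A,1_A,1_A)\ge1/\qp(\delta)$.
\end{lemma}
\begin{proof}
This is Varnavides's averaging argument. By \cite{JLLOS}, there is an integer $K\le\qp(\delta)$ such that every subset of $[K]^2$ of density at least $\delta/4$ contains a corner $(n,n'),(n+j,n'),(n,n'+j)$ with $j\ne0$. Choose $x\in V(M)$ and $u\in\prod_j[\pm\eta M^j/K]$ uniformly. With probability at least $\delta/4$, the set
\[\{(n,n')\in[K]^2:x+(nu,n'u)\in A\cap(I^\circ\times I^\circ)\}\]
has density at least $\delta/4$. There are at most $2K^3$ corners in $[K]^2$, so $\E_u\Lambda_{ju}(1_A,1_A,1_A)\ge\delta/(8K^3)$ for some $0<|j|<K$. The map $u\mapsto ju$ is injective, and its image is a subset of $\mc T$ of density at least $(3K)^{-d}$.
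\end{proof}

In the next two lemmas, $0<\eps\le\eta$ and $M\ge\exp(\qp(\eps))$.

\begin{lemma}\label{lem:difference}
Suppose that $f_0,f_1,f_2$ are $1$-bounded and $|\wt\Lambda(f_0,f_1,f_2)|\ge\eps$. For each $i$, there are a $(1/\qp(\eps))$-refinement $Q'$ and cut functions $\phi_{Q'}$ of type $i$ such that
\[\E_{Q'}\E_{x\in Q'}f_i(x)\phi_{Q'}(x)\ge1/\qp(\eps).\]
\end{lemma}
\begin{proof}
The cutoff $1_{I^\circ}(a)1_{I^\circ}(b)$ is a cut function of type $0$, so we may absorb it into $f_0$. If $|\Lambda^\gamma(f_0,f_1,f_2)|\ge\eps/2$, apply Proposition~\ref{prop:local} with $M_*=\lfloor\eta M\rfloor$ and choose a sign on each grid.

Otherwise $|\Lambda^{\mathrm{Model}}(f_0,f_1,f_2)|\ge\eps/2$. Let $M'=\lfloor M^{1/2}\rfloor$, and average over $(a',b')\in I_{M'}^2$ after replacing $(a,b,t)$ by
\[(a+a',\,b+b',\,t-a'-b'),\qquad(a,\,b+b',\,t+a'),\qquad\text{or}\qquad(a+a',\,b,\,t+b'),\]
according as $i=0$, $1$, or $2$. This changes the count by $O(\eta^{-1}M^{-1/2})$. The argument of $f_i$ moves by $(a',b')$, and the other two factors form a cut function of type $i$ in $(a',b')$. Fix the best $t$ for each initial position of the argument of $f_i$. Discarding the proportion $O(M^{-1/2})$ of translates that leave $I_M^2$, we obtain the claim with a random translate having $q=1$.
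\end{proof}

\begin{lemma}\label{lem:cut}
Let $\phi_0=X_0(a)Y_0(b)$, $\phi_1=Y_1(b)Z_1(a+b)$, and $\phi_2=X_2(a)Z_2(a+b)$ be cut functions, and put $\zeta(a,b)=Z_1(a+b)Z_2(a+b)$. If $|\wt\Lambda(\phi_0,\phi_1,\phi_2)|\ge\eps$, then for some $c=c(d)>0$ there is a $c$-refinement $Q'$ of $Q$ with
\[\E_{Q'}|\E_{x\in Q'}\zeta(x)-\E_{x\in Q}\zeta(x)|\gg\eps^{d+1}.\]
\end{lemma}
\begin{proof}
Write $I=I_M$, $X=1_{I^\circ}X_0X_2$, and $Y=1_{I^\circ}Y_0Y_1$. Then
\[\Lambda_t(\phi_0,\phi_1,\phi_2)=\E_{a,b\in I}X(a)Y(b)(Z_1Z_2)(a+b+t).\]
This would not depend on $t$ if $Z_1Z_2$ were constant. So, with $Z=(Z_1Z_2-\E_{x\in Q}\zeta(x))1_{I+I}$, some $t\in\mc T$ satisfies
\[|\E_{a,b\in I}X(a)Y(b)Z(a+b+t)|\ge\eps/2.\]
Fourier inversion on $\Z^d$, Cauchy--Schwarz, and Parseval's identity give $\theta\in\mathbf R^d$ with
\[\Big|\sum_zZ(z)\exp(2\pi i\,\theta\cdot z)\Big|\ge\eps|I|/2.\]
By \eqref{eq:recur}, choose $q\le M^{1/4}$ and $M'=\lfloor M^{c'}\rfloor\le M^{1/4}$ so that $\snorm{\theta\cdot(q\star a')}_{\mathbf R/\Z}\le1/100$ for all $a'\in I_{M'}$. Then the function
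\[\overline Z(z)=\E_{a',b'\in I_{M'}}Z(z+q\star(a'+b'))\]
satisfies $\sum_z|\overline Z(z)|\ge\eps|I|/4$ and $|\overline Z|\le2$.

Let $Q'=(a_0,b_0)+q\star I_{M'}^2$ be a random translate. The quantity in the statement is $\E|\overline Z(a_0+b_0)|$. Discard from the support of $\overline Z$ the points outside $I+I$ or within relative distance $c''\eps$ of its boundary. For small $c''$, there are at most $\eps|I|/16$ of these. Each remaining point equals $a_0+b_0$ with probability $\gg\eps^d/|I|$, and the lemma follows.
\end{proof}

\subsection{Transference on a random grid}
\begin{proposition}\label{prop:transfer}
Let $0<\beta\le\eta$, let $M\ge\exp\exp(\qp(\beta))$, and let $f\colon I_M^2\to[0,1]$. There is a random grid $Q\subseteq I_M^2$, always of scale at least $1/\beta$, such that a uniform point of $Q$ is within $\beta$ of uniform on $I_M^2$ in total variation, and
\[\E_Q|\wt\Lambda_Q(f,f,f)|<\beta.\]
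\end{proposition}
\begin{proof}
\noindent\textbf{Step 1: Parameters and energies.}
Define, successively for $i=0,1,2$,
\[B_i=\prod_{j<i}J_j,\qquad T_i=\frac{100B_i}\beta,\qquad\eps_i=\frac\beta{20B_iT_i},\qquad\rho_i=\frac{\eps_i}{\qp(\eps_i)},\qquad J_i=\lceil2\rho_i^{-2}\rceil,\]
where $1/\qp(\eps_i)$ is the correlation in Lemma~\ref{lem:difference}. Put $\eps_3=\beta/(20J_0J_1J_2)$. All these numbers and their reciprocals are at most $\qp(\beta)$.

We maintain a random grid $Q$, together with functions $g_0,g_1,g_2$ on $Q$ that may depend on the earlier random choices. They have the form $g_i=\rho_i\sum_{n\le n_i}\phi_{i,n}$, where $\phi_{i,n}$ is a cut function of type $i$ with a specified factorization and $n_i$ is not random. Initially $Q=I_M^2$ and $n_0=n_1=n_2=0$.

The functions $g_i$ may be large, so we use a truncated energy. Let
\[\chi_i(v)=\max(-T_i,\min(T_i,v)),\qquad\Psi_i(v)=\int_0^v\chi_i(v')\,dv'.\]
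Then $\Psi_i\ge0$, and
\begin{equation}\label{eq:huber}
\Psi_i(v-v')\le\Psi_i(v)-v'\chi_i(v)+\tfrac12v'^2,\qquad T_i|v-\chi_i(v)|\le\Psi_i(v).
\end{equation}
Let $\zeta_{n,n'}$ be the function that Lemma~\ref{lem:cut} associates with $\phi_{1,n}$ and $\phi_{2,n'}$. Define
\[\mc E_i=\E_Q\E_{x\in Q}\Psi_i(f(x)-g_i(x)),\qquad\mc V=\sum_{n\le n_1}\sum_{n'\le n_2}\E_Q\big(\E_{x\in Q}\zeta_{n,n'}(x)\big)^2.\]
Initially $\mc E_i\le1/2$ and $\mc V=0$. When we refine, we restrict all the functions to the new grids. Apart from the total variation errors, refinement preserves each $\mc E_i$, and by convexity it does not decrease any term of $\mc V$. We account for these errors in Step~3. Throughout, we will have $\mc E_i\le1$ and $n_i\le J_i$, so that $|g_i|\le J_i$.

\smallskip
\noindent\textbf{Step 2: One round of the iteration.}
Suppose that $\E_Q|\wt\Lambda_Q(f,f,f)|\ge\beta$. We have
\[\wt\Lambda(f,f,f)=\wt\Lambda(f-g_0,f,f)+\wt\Lambda(g_0,f-g_1,f)+\wt\Lambda(g_0,g_1,f-g_2)+\wt\Lambda(g_0,g_1,g_2).\]
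Replace $f-g_i$ by $r_i=\chi_i(f-g_i)$ in the first three terms. By \eqref{eq:huber}, each replacement has mean absolute error at most $2B_i\mc E_i/T_i\le\beta/50$. So one of the four resulting terms has mean absolute value at least $\beta/5$.

Suppose first that it is the term containing $r_i$. Divide $r_i$ by $T_i$, and $g_j$ by $J_j$ for $j<i$, to make all three functions $1$-bounded. The term now has mean absolute value at least $4\eps_i$ and is bounded by $2$. It therefore has absolute value at least $\eps_i$ with probability at least $\eps_i$. On these grids apply Lemma~\ref{lem:difference}. Leave the other grids unchanged, with $\phi=0$ on them. For the new random grid,
\[\E_Q\E_{x\in Q}r_i(x)\phi(x)\ge\rho_i.\]
Replace $g_i$ by $g_i+\rho_i\phi$. This increases $n_i$ by one and, by \eqref{eq:huber}, lowers $\mc E_i$ by at least $\rho_i^2/2$. Any terms added to $\mc V$ are nonnegative.

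Suppose instead that $\E_Q|\wt\Lambda_Q(g_0,g_1,g_2)|\ge\beta/5$. For some indices $n'',n,n'$ we then have
\[\E_Q|\wt\Lambda_Q(\phi_{0,n''},\phi_{1,n},\phi_{2,n'})|\ge4\eps_3.\]
With probability at least $\eps_3$, Lemma~\ref{lem:cut} applies with $\eps=\eps_3$. Refine these grids as in that lemma. The term of $\mc V$ indexed by $(n,n')$ increases by the mean conditional variance of the new averages of $\zeta_{n,n'}$, which is $\gg\eps_3^{2d+3}$.

\smallskip
\noindent\textbf{Step 3: Termination.}
Without the total variation errors, $g_i$ could be updated at most $\rho_i^{-2}$ times, since $\mc E_i\ge0$. Since $\mc V\le J_1J_2$, there could be at most $O(J_1J_2\eps_3^{-2d-3})$ rounds of the second kind. Let $R\le\qp(\beta)$ be an integer greater than twice the sum of these bounds.

Each round uses $\kappa$-refinements, where $\kappa=1/\qp(\beta)$. During the first $R$ rounds, all scales are at least $M_1=M^{\kappa^R}$ and each total variation error is at most $1/M_1$. Our hypothesis on $M$ gives $M_1\ge\exp(\qp(\beta))$, with as large a constant as we wish. So the scale hypotheses of Lemmas~\ref{lem:difference} and~\ref{lem:cut} hold. During these rounds $|g_i|\le R$, and the accumulated error in each of $\mc E_0,\mc E_1,\mc E_2,\mc V$ is $O(R^3/M_1)$, which is less than $1/10$. It follows inductively that $\mc E_i\le1$ and $n_i\le J_i$, as claimed, and that the process stops in fewer than $R$ rounds. The final random grid has the required properties, since $R/M_1\le\beta$.
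\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $\beta_0=1/\qp(\delta)$ be the bound in Lemma~\ref{lem:model}, and put $\beta=\min(\eta,\delta\beta_0/4)$. Since $\qp(\beta)$ is a quantity of the form $\qp(\delta)$, Proposition~\ref{prop:transfer} applies to $f=1_A$ when $C$ is large enough. Let $Q$ be the resulting random grid.

On each grid, the complement of $I^\circ\times I^\circ$ has density at most $2d(2\eta+2\beta)\le\delta/10$. Hence $A\cap(I^\circ\times I^\circ)$ has expected density at least $3\delta/4$ in $Q$, and it has density at least $\delta/2$ with probability at least $\delta/4$. By Lemma~\ref{lem:model}, $\E_Q\Lambda_Q^{\mathrm{Model}}(f,f,f)\ge\beta$. Therefore
\[\E_Q\Lambda_Q^\gamma(f,f,f)>0.\]
Some grid $x_0+q\star I_{M'}^2$ thus contains, in its own coordinates, a configuration in $A$ with parameter $y\ge1$. In the original coordinates this is a configuration with parameter $qy$.
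\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $N$ is large and $S$ is nonempty. Write $P_1(y)=\sum_{j=1}^dp_jy^j$ and $P_2(y)=\sum_{j=1}^dp_j'y^j$, and define a homomorphism $\pi\colon\Z^d\times\Z^d\to\Z^D$ by
\[\pi(a,b)=\sum_{j=1}^d(a_jp_j+b_jp_j').\]
Then $\pi(\gamma(y),0)=P_1(y)$ and $\pi(0,\gamma(y))=P_2(y)$. Take $M=\lfloor N^{1/(2d)}\rfloor$, so that $\pi(I_M^2)\subseteq[\pm N]^D$. Averaging over $x\in\{-N,\ldots,2N\}^D$, we find $x$ for which
\[A=\{v\in I_M^2:x+\pi(v)\in S\}\]
has density at least $\delta=|S|/(10(4N)^D)$. A configuration in $A$ as in Theorem~\ref{thm:moment} would map to a forbidden configuration in $S$. So $\log\log\log M<\log^C(1/\delta)$, and the theorem follows with $c=1/(2C)$.
\end{proof}

\end{document}
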